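\documentclass[12pt]{article}
\usepackage[UKenglish]{babel}
\usepackage[margin=2.25cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\def\eps{\varepsilon}
\def\pa{\partial}
\def\Ric{\operatorname{Ric}}
\def\dv{\operatorname{div}}
\def\tr{\operatorname{tr}}
\def\grad{\operatorname{grad}}
\def\bz{{\bf z}}\def\bp{{\bf p}}\def\bv{{\bf v}}\def\bw{{\bf w}}
\def\bF{{\bf F}}\def\bL{{\bf L}}\def\bG{{\bf G}}\def\bT{{\bf T}}\def\bH{{\bf H}}
\def\cO{\mathcal O}

\begin{document}

\begin{center}
\textbf{\Large Vacuum spacetimes from moving membranes:}\\[2mm]
\textbf{\Large validity of the large $D$ membrane paradigm}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent The large $D$ membrane equations are shown to govern exact solutions of the vacuum Einstein equations. Take any analytic, periodic initial shape and subluminal velocity, of any amplitude. In every sufficiently high dimension $D$ there is a vacuum spacetime, with Kaluza--Klein asymptotically flat data, which follows the resulting membrane to all orders in $1/D$ for a time independent of $D$. A local version holds without periodicity, away from the axis of rotation. In particular, large $D$ horizons need not be stationary at leading order. The membrane equations are in general ill-posed in Sobolev spaces, so a scale of analytic spaces is used to build a metric whose Ricci tensor is exponentially small in $D$. This metric is then corrected using estimates for the constraint and evolution equations that are uniform in the dimension. No stability hypothesis is made.
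\end{abstract}

\section{Introduction}

When the dimension $D$ of spacetime is large, the gravitational field of a black hole is confined to a layer of thickness $1/D$ about its horizon (\textsc{Emparan, Suzuki \& Tanabe}~\cite{est13}). The large $D$ membrane paradigm of \textsc{Bhattacharyya et al.}~\cite{bdmms} is a perturbation theory built on this observation. It replaces the black hole by a hypersurface in Minkowski space carrying a velocity field, and it replaces the Einstein equations by equations of motion for these objects.

To give the limit a meaning, fix $q\ge1$, put $D=N+q+2$ and $\eps=1/N$, and impose $SO(N+1)$ symmetry, as in \cite{bdmms}. The Minkowski metric is $\eta+S^2d\Omega_N$, where $d\Omega_N$ is the round metric on $\mathbb S^N$ and
\[
\eta=\langle\cdot,\cdot\rangle=-dt^2+|dy|^2+dS^2,\qquad x=(t,y)\in\mathbb R^{1+q},\quad S>0 .
\]
A membrane is a timelike graph $S=R(x)$, with induced metric $m$ and outward unit normal $n$, together with a future unit timelike tangent field $u$. Put
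\[
w=\big(1+|\pa_yR|^2-(\pa_tR)^2\big)^{1/2},\quad k=\frac1{Rw},\quad Z=w\grad_mR,\quad O=\langle n-u,\cdot\rangle .
\]
The mean curvature in $D$ dimensions is $Nk+\cO(1)$, and the membrane equations are
\begin{equation}\label{mem}
u(R)=0,\qquad \mathcal M:=(\mathcal L_um)(Z,\cdot)-d\log k-\langle\nabla_uu,\cdot\rangle=0\quad\mbox{on }u^\perp .
\end{equation}
The paradigm asserts that solutions of (\ref{mem}) correspond to vacuum spacetimes. \textsc{Dandekar et al.}~\cite{ddmms} established the correspondence to all orders as a formal series in $1/D$. The theory has been extended and applied widely, alongside a parallel theory for stationary horizons and their ripples of height $1/D$ (e.g.\ \cite{bmmt,esstt,est15,hkm} and the review of \textsc{Emparan \& Herzog}~\cite{eh}).

These derivations do not decide whether the series describes any actual spacetime, and there are grounds for doubt. \textsc{Emparan, Rafecas-Ventosa \& Way}~\cite{erw} argue that effective equations on horizon lengths of order one are ill-posed. They take the leading order shape to be stationary, noting that the necessity of this has not been proved in general, and they expect time-dependent deformations of order one to lie outside the scope of the membrane equations. To our knowledge there is no previous theorem comparing general solutions of (\ref{mem}) with solutions of the Einstein equations.

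Such a theorem is proved here. For every analytic solution of (\ref{mem}) that is periodic in $y$, and all large $N$, we construct a Ricci-flat metric $h+\varrho^2d\Omega_N$ and a function $R^\eps=R+\cO(1/N)$ such that
\begin{equation}\label{intro-est}
\Big|h-\eta-\Big(\frac{R^\eps}{S}\Big)^{N/w^2}O\otimes O\Big|+N\Big|\log\frac\varrho S\Big|\le\frac CN\,(1+S-R^\eps)^{-\nu N}
\end{equation}
for $0\le t\le T$ and $S\ge R^\eps-1/N$. The positive constants $C,T,\nu$ do not depend on $N$. The full statements are Theorems \ref{main} and \ref{allorders}.

There are two obstacles. The first is ill-posedness, which we meet by taking analytic data, as is done for modulation equations of mixed type by \textsc{Bridges, Kostianko \& Schneider}~\cite{bks}. The second is that the curvature in the layer is of order $N^2$. Energy estimates therefore allow errors to grow like $e^{CNt}$, which overwhelms every fixed truncation of the series. We make the residual as small as $e^{-cN}$, by iterating a number of times proportional to $N$ in the manner of \textsc{Neishtadt}~\cite{nei}. The growth is then harmless for $t<c/C$.

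The proof has three steps. Firstly, the structure of the Einstein equations in the layer is worked out in \S\ref{sec-formal}, and the analytic framework is set up in \S\ref{sec-ck}. Secondly, exponentially accurate metrics are built in \S\ref{sec-approx}. Thirdly, in \S\ref{sec-exact} the constraints are solved out to infinity and the data are evolved. Consequences and limitations are discussed in \S\ref{sec-cr}, and an appendix records the properties of the norms.
\medskip

\noindent{\bf Remarks.} (a) All estimates are made on the $(q+2)$-dimensional orbit space, where $N$ is only a parameter. (b) Constants $c,C>0$ may change from line to line but never depend on $N$. The symbol $\pa^j$ stands for any derivative of order $j$.

\section{Formal derivation of the membrane equations}\label{sec-formal}

For $g=h+\varrho^2d\Omega_N$ and $\chi=d\log\varrho$, the warped product formulae give $\Ric(g)=N^2E-NE_*\varrho^2d\Omega_N$, where
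\begin{equation}\label{EE}
E=\eps^2\Ric(h)-\eps(\nabla\chi+\chi\otimes\chi),\qquad E_*=\eps\dv\chi+|\chi|^2-(1-\eps)\varrho^{-2}.
\end{equation}
Take any membrane, not necessarily a solution of (\ref{mem}), and write
\[
u=u^0\xi,\qquad \xi=\pa_t+v^i\pa_i,\qquad Y=(R,\pa_yR,\pa_tR,v),\qquad\lambda=\xi(\log R).
\]
Call $Y$ admissible if $R>0$ and $\xi$ is timelike for $m$. Indices $i,j$ run from $1$ to $q$ and $a,b$ from $0$ to $q$. Until \S\ref{sec-exact}, $\pa$ means $\pa_x$.

Introduce coordinates near the membrane by
\begin{equation}\label{coords}
(x,r)\mapsto(x,R(x))+r\ell(x),\qquad \ell=(n-u)/k,\qquad s=r/\eps .
\end{equation}
Then $\pa_r=\ell$ is null, and $O=k\langle\ell,\cdot\rangle=-u_a(x)dx^a$. Put $\beta^i=dy^i-v^idt$ and $e_i=\pa_i+u_iu$, so that $\ker O$ is spanned by $\pa_r$ and the $e_i$. The ansatz is
\begin{equation}\label{ansatz}
h=\eta+(e^{-s}-A)O^2+2U_i\beta^iO+B_{ij}\beta^i\beta^j,\qquad \varrho=Se^{\eps\psi},
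\end{equation}
where $H=(A,U,B,\psi)$ depends on $(x,s)$ and
\begin{equation}\label{bc}
A=0,\quad U=0\qquad\mbox{at }s=0 .
\end{equation}
This gauge and normalisation follow \cite{ddmms}, except that we extend the membrane data along null lines. Note that $\ell^\flat:=h(\ell,\cdot)=O/k$ does not depend on $r$, so $\ell$ is null and $\nabla_\ell\ell=0$ for $h$ as well.

We call
\[
\mathcal E=\big(E(\pa_r,\pa_r),\,E(\pa_r,e_i),\,E(e_i,e_j),\,E_*\big)=:(E_{rr},E_{ri},E_{ij},E_*)
\]
the main components. Let $\bp$ be the list consisting of $\eps$, $r$, $(\eps\pa)^jY$ for $j=1,2$, and $r(\eps\pa)^j\pa Y$ for $j=0,1,2$. Let $\bH$ be the list of all $\pa_s^i(\eps\pa)^jH$ with $i+j\le2$, \emph{omitting} $\pa_s^2A$. A prime denotes $\pa_s$.

\begin{lemma}\label{lem-main}
We have $\mathcal E=\Phi(Y,\bp,e^{-s},\bH)$, where $\Phi(Y,\bp,f,\bH)$ does not depend on $N$, is holomorphic near $(Y,0,f,0)$ for all admissible $Y$ and all $f\in\mathbb C$, and vanishes when $(f,\bH)=0$. If $\bp$ and the entries of $\bH$ containing $\eps\pa$ are set to zero then, up to terms quadratic in $(\lambda,\bH)$,
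\begin{equation}\label{ode}
\begin{aligned}
E_{ij}&=-\tfrac12k^2e^{-s}\big((e^s-1)B_{ij}'\big)', & E_{rr}&=-(\psi+\tfrac12\tr B)'',\\
E_{ri}&=\tfrac12k\,(U_i''+U_i'+B_{ij}'Z^j), & E_*&=k^2(A'+A)+ku^0e^{-s}\lambda+\mathcal R .
\end{aligned}
\end{equation}
Here $Z_i=m(Z,e_i)$, and indices are raised with $m(e_i,e_j)$. The term $\mathcal R$ is linear in $U,B,\psi$ and their first two $s$-derivatives, with coefficients analytic in $Y$ and polynomial in $e^{-s}$.
\end{lemma}

\begin{proof}
In the coordinates (\ref{coords}) the components of $h$ are analytic functions of $(Y,r\pa Y,f,H)$ with $f=e^{-s}$. Since $O$ is null, $\det h$ does not depend on $f$. The function $\varrho$ and the components of $\chi$ are analytic in $(r,Y,r\pa Y,\eps\psi,\psi',\eps\pa\psi)$. Every derivative in (\ref{EE}) carries a factor $\eps$, and $\eps\pa_r=\pa_s$. This gives the form of $\Phi$.

Each term of $\Ric(h)$ containing $A''$ has either $O$ in a free slot or the factor $h^{-1}(O,O)=0$, so $A''$ is absent from $\mathcal E$. Minkowski space is Ricci-flat, so subtracting $\Phi(Y,\bp,0,0)$ from $\Phi$ does not alter the identity $\mathcal E=\Phi$.

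To obtain (\ref{ode}), regard $Y$ as constant and put $\tilde s=s/k$, $O=d\tau$ and $F=1-e^{-s}$. We must evaluate $\Ric(h)-\nabla\chi$ and $\dv\chi+|\chi|^2-R^{-2}$ for
\begin{gather*}
h=2\,d\tau\,d\tilde s-(F+A)d\tau^2+2U_i\beta^id\tau+\big(m(e_i,e_j)+B_{ij}\big)\beta^i\beta^j,\\
\chi=(k-u^0\lambda)\,d\tilde s+u^0\lambda\,d\tau+kZ_i\beta^i+d\psi .
\end{gather*}
With a dot for $\pa_{\tilde s}$, to first order in $H$ the relevant Christoffel symbols and curvatures are
\begin{gather*}
\Gamma^\mu_{\tilde s\tilde s}=0,\quad\Gamma^{\tilde s}_{\tilde si}=\tfrac12\dot U_i,\quad\Gamma^j_{\tilde si}=\tfrac12\dot B^j_i,\quad\Gamma^{\tilde s}_{ij}=-\tfrac12F\dot B_{ij},\\
\Ric_{\tilde s\tilde s}=-\tfrac12\tr\ddot B,\quad\Ric_{\tilde si}=\tfrac12\ddot U_i,\quad\Ric_{ij}=-\tfrac12\pa_{\tilde s}(F\dot B_{ij}).
\end{gather*}
These give $E_{rr}$, $E_{ri}$ and $E_{ij}$. Finally,
\[
E_*=\pa_{\tilde s}\chi^{\tilde s}+\tfrac12\chi^{\tilde s}\pa_{\tilde s}\log|\det h|+|\chi|^2-R^{-2}.
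\]
The function $A$ enters only through $h^{\tilde s\tilde s}=F+A+\cO(U^2)$, and contributes $k^2(A'+A)$. At $H=0$ we have $|\chi|^2=R^{-2}-e^{-s}(k-u^0\lambda)^2$, and so $E_*=e^{-s}(k-u^0\lambda)u^0\lambda$.
\end{proof}

The operators in (\ref{ode}) correspond to those in Table 2 of \cite{ddmms}. We obtain the membrane equations from the remaining components at $r=0$, using the Raychaudhuri and Damour identities. \textsc{Eling \& Oz}~\cite{eo} derived fluid equations from these identities in a similar way. Put
\[
J=(Y,H,H',\eps\pa Y,\eps\pa H)\big|_{s=0}.
\]
Call an expression \emph{quasilinear} if it has the form $G^a(\eps,J)\pa_aJ+G(\eps,J)$, with coefficients holomorphic near $\eps=0$, $J=(Y,0,0,0,0)$ for admissible $Y$.

\begin{lemma}\label{lem-hor}
There are $\kappa$ and $\omega_i$, with $\eps\kappa\neq0$ and $\eps\omega_i$ analytic in $(\eps,J)$, and quasilinear expressions $Q_0,Q_1,\dots,Q_q$, such that on $r=0$
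\begin{equation}\label{hor}
\frac\eps\kappa\Ric(g)(\xi,\xi)=\lambda+\eps Q_0,\qquad \eps\Ric(g)\Big(\xi,\pa_i-\frac{\omega_i}\kappa\xi\Big)=Q_i .
\end{equation}
When $H=0$ and $\eps=0$,
\begin{equation}\label{Qlim}
Q_i=\frac k{2u^0}\mathcal M(e_i)+c_i^a(Y)\pa_a\lambda+c_i(Y,\pa Y)\lambda
\end{equation}
with analytic coefficients $c_i^a,c_i$.
\end{lemma}

\begin{proof}
By (\ref{bc}), the metric induced on $r=0$ is $m+O^2+B_{ij}\beta^i\beta^j+\varrho^2d\Omega_N$. Its kernel is spanned by $\xi$, so $r=0$ is a null hypersurface generated by $\xi$, with $\xi(t)=1$. Let $\Theta$ be half the Lie derivative of the induced metric along $\xi$, and $\theta$ its trace on the sections $t=\mathrm{const}$. Let $\underline\xi$ be the null normal to the sections with $g(\xi,\underline\xi)=1$. For tangent $X$ put $\omega(X)=g(\nabla_X\xi,\underline\xi)$, and put $\kappa=\omega(\xi)$. The Raychaudhuri and Damour identities, valid for any metric (\cite[\S6]{gj}, \cite[\S III]{eo}), are
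\begin{equation}\label{RD}
\begin{aligned}
\Ric(\xi,\xi)&=\kappa\theta-\xi(\theta)-|\Theta|^2,\\
\Ric(\xi,\pa_i)&=d\omega(\xi,\pa_i)+\theta\omega_i-\pa_i\theta+(\dv\Theta)_i .
\end{aligned}
\end{equation}
The divergence is taken on the sections, and we have used $d\omega(\xi,\cdot)=\mathcal L_\xi\omega-d\kappa$.

The vector $\underline\xi$ is $ku^0\pa_r$ plus a tangent vector analytic in $(Y,B)$. In the Koszul formula for $\omega(X)$, the only term of order $N$ comes from $-\frac12(\pa_rg)(X,\xi)$. Hence
\[
\eps\omega=\tfrac12k\big((1+A')O-U_i'\beta^i\big)+\mbox{terms linear in }(\eps\pa Y,\eps\pa H),
\]
and $\eps\kappa$ is close to $k/(2u^0)$. Let $\bar\Theta$ be the orbit space part of $\Theta$, which is linear in $\pa(Y,B)$. The spherical part is $\xi(\log\varrho)\varrho^2d\Omega_N$. Therefore
\begin{gather*}
\eps\theta=\lambda+\eps\big(\xi(\psi)+\tr\bar\Theta\big),\qquad \eps|\Theta|^2=(\xi\log\varrho)^2+\eps|\bar\Theta|^2,\\
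\eps\dv\Theta=\bar\Theta(\grad\log\varrho,\cdot)-\xi(\log\varrho)\,d\log\varrho+\eps\dv\bar\Theta ,
\end{gather*}
where the operations on the right refer to the $q$-dimensional sections. Thus $\eps\omega$ and $\eps\theta$ are analytic in $(\eps,J)$, while $\eps\dv\Theta$ and $Q:=\xi(\eps\theta)+\eps|\Theta|^2$ are quasilinear. By (\ref{RD}), the left sides of (\ref{hor}) equal
\[
\eps\theta-\frac{\eps Q}{\eps\kappa}\qquad\mbox{and}\qquad d(\eps\omega)(\xi,\pa_i)+\eps(\dv\Theta)_i-\pa_i(\eps\theta)+\frac{\omega_i}\kappa Q .
\]
The large term $\eps\theta\omega_i$ has cancelled, and (\ref{hor}) follows.

When $H=0$ and $\eps=0$ we have $\eps\omega=\frac12kO$, $\eps\theta=\lambda$ and $Q=\xi(\lambda)+\lambda^2$. Moreover
\[
d(kO)(u,e_i)=-e_i(k)-k\langle\nabla_uu,e_i\rangle .
\]
Also $2u^0\bar\Theta=\mathcal L_um$ on $u^\perp$, and the gradient of $\log R$ on a section is $kZ+\cO(\lambda)$ modulo $\xi$. This gives (\ref{Qlim}).
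\end{proof}

Letting $\eps\to0$ in (\ref{hor}) recovers (\ref{mem}). The covariant equations (1.2)--(1.3) of \cite{ddmms} are $\nabla\cdot u=0$ and
\[
\mathcal K^{-1}(\nabla^2u-\nabla\mathcal K)+\mathrm{II}(u,\cdot)-\nabla_uu=0\quad\mbox{on }u^\perp,
\]
where $\mathrm{II}$ is the second fundamental form and $\mathcal K$ its trace. Their limit is also (\ref{mem}). Indeed $\nabla\cdot u=Nu(\log R)+\cO(1)$, and when $u(R)=0$ we have $\nabla^2u=Nk\nabla_Zu+\cO(1)$ and $\mathrm{II}(u,X)=\langle\nabla_Xu,Z\rangle$.

\section{Cauchy--Kowalevskaya theory in analytic spaces}\label{sec-ck}

Let $\Omega$ be a flat torus $\mathbb T^q$ or a closed ball in $\mathbb R^q$. For $0<\alpha\le1$, $0<\sigma\le1$ and a function $F(t,y)$ with values in a Banach space, set
\[
\|F\|_\sigma=\sum_{l\ge0}\frac{\sigma^l}{l!}|F|_l,\qquad |F|_l=\max_{i+j=l}\ \sup_{y\in\Omega}\big|(\alpha\pa_t)^i\pa_y^jF(0,y)\big| .
\]
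Functions are identified with their Taylor series in $t$. These are majorant norms of classical type (cf.\ \cite{ovs,wag}). Write $\pa_t^{-1}=\int_0^t$. The following facts are proved in Appendix \ref{app}.

\begin{description}
\item{1)} $\|FG\|_\sigma\le\|F\|_\sigma\|G\|_\sigma$, and $|F(t,y)|\le\|F\|_\sigma$ for $|t|\le\alpha\sigma$, $y\in\Omega$.
\item{2)} For $0<d<\sigma$,
\begin{equation}\label{cauchy}
\|\pa F\|_{\sigma-d}\le\frac{\|F\|_\sigma}{\alpha d},\qquad\|\pa_t^{-1}F\|_\sigma\le\alpha\|F\|_\sigma,\qquad\|\pa_t^{-1}\pa_yF\|_\sigma\le\alpha\|F\|_\sigma .
\end{equation}
\item{3)} Let $G(x,z)$ be bounded and holomorphic on a complex neighbourhood of $\{t=0,\ y\in\Omega,\ z=0\}$. There are $\sigma_0,c,C$, independent of $\alpha$, such that $\|G(\cdot,0)\|_\sigma\le C$ and $\|G(\cdot,F)-G(\cdot,0)\|_\sigma\le C\|F\|_\sigma$ whenever $\sigma\le2\sigma_0$ and $\|F\|_\sigma\le c$.
\end{description}

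By (\ref{cauchy}), the operator $\eps\pa$ becomes small if a width $\Lambda\eps$ is given up, with $\Lambda$ large. This can be done a number of times proportional to $1/\eps$.

\begin{theorem}\label{thm-it}
Let $\mathcal X_\sigma$ and $\mathcal Y_\sigma$, $0<\sigma\le\sigma_0$, be scales of Banach spaces with norms increasing in $\sigma$. Let $\bL:\mathcal X_\sigma\to\mathcal Y_\sigma$ be linear, with a right inverse $\bG$ that is the same for all $\sigma$ and has norm at most $C_0$. Suppose that $\|\bF(0)\|_{\sigma_0}\le M\eps/(2C_0)$ and
\begin{equation}\label{lip}
\|\bF(\bz)-\bF(\tilde\bz)-\bL(\bz-\tilde\bz)\|_{\sigma-\Lambda\eps}\le\frac1{2C_0}\|\bz-\tilde\bz\|_\sigma
\end{equation}
whenever $\|\bz\|_\sigma,\|\tilde\bz\|_\sigma\le M\eps$. Put $\bT=\bG(\bL-\bF)$, $j_*=\lfloor\sigma_0/(2\Lambda\eps)\rfloor$ and $\bz^\eps=\bT^{j_*}(0)$. Then
\[
\|\bz^\eps\|_{\sigma_0/2}\le M\eps,\qquad\|\bF(\bz^\eps)\|_{\sigma_0/2}\le2^{-j_*}M\eps/C_0 .
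\]
Moreover, if $\|\tilde\bz\|_{\sigma_0}\le M\eps$ then
\begin{equation}\label{compare}
\|\bz^\eps-\tilde\bz\|_{\sigma_0/2}\le2^{-j_*}M\eps+2\|\bT(\tilde\bz)-\tilde\bz\|_{\sigma_0-\Lambda\eps}.
\end{equation}
\end{theorem}

\begin{proof}
Put $\sigma_j=\sigma_0-j\Lambda\eps$ and $\bz_j=\bT^j(0)$. By (\ref{lip}), $\bT$ halves distances while passing from $\sigma_j$ to $\sigma_{j+1}$. By induction, $\|\bz_{j+1}-\bz_j\|_{\sigma_j}\le2^{-j-1}M\eps$ and $\|\bz_{j+1}\|_{\sigma_j}\le M\eps$. Since $\bF(\bz_j)+\bL(\bz_{j+1}-\bz_j)=0$, applying (\ref{lip}) to $\bz_{j+1}$ and $\bz_j$ bounds $\bF(\bz_{j+1})$. Finally, (\ref{compare}) follows by iterating
\[
\|\bz_{j+1}-\tilde\bz\|_{\sigma_{j+1}}\le\tfrac12\|\bz_j-\tilde\bz\|_{\sigma_j}+\|\bT(\tilde\bz)-\tilde\bz\|_{\sigma_1}.\qedhere
\]
\end{proof}

\subsection{Local existence for the membrane equations}

\begin{theorem}\label{thm-mem}
At every admissible $Y$ with $\lambda=0$, the matrix of coefficients of $(\pa_t^2R,\pa_tv)$ in $(\pa_t\lambda,\mathcal M(e_i))$ is invertible. Consequently, if $R_0>0$ and $v_0$ are analytic near $\Omega$ and $|v_0|<1$, then (\ref{mem}) has a unique analytic solution $(R^*,v^*)$ near $\{0\}\times\Omega$ with these initial values.
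\end{theorem}

\begin{proof}
Change $(\pa_t^2R,\pa_tv)$ at a point by a vector $W$. The ambient derivatives $\pa_tn$ and $\pa_tu$ change by $-a\grad_mt$ and $b+au^0n$ respectively, where $a\in\mathbb R$, $b\in u^\perp$ is tangent, and $W\mapsto(a,b)$ is an isomorphism. We have $\pa_S=(Z+n)/w$, $u(R)=\langle u,\pa_S\rangle$ and $k=\langle n,\pa_S\rangle/R$. So $W$ lies in the kernel exactly when
\[
\langle b,Z\rangle+au^0=0,\qquad(Z^0-u^0)b^\flat+\big(\langle b,Z\rangle+aZ^0\big)dt=0\quad\mbox{on }u^\perp,
\]
where $Z^0=Z(t)=-\pa_tR/w$.

Since $\lambda=0$, we have $\pa_tR=-v\cdot\pa_yR$, $u^0=(1-|v|^2)^{-1/2}$ and $w^2\ge1+(1-|v|^2)|\pa_yR|^2$. Hence $|Z^0|<u^0$. The two conditions give $b^\flat=-a\,dt$ on $u^\perp$. As $Z\in u^\perp$, the first becomes $a(u^0-Z^0)=0$. Thus $a=0$ and $b=0$.

With $p=\pa_yR$, the system (\ref{mem}) can therefore be written as $\pa_tR=-v\cdot p$, $\pa_tp=-\pa_y(v\cdot p)$, together with an analytic expression for $\pa_tv$ in terms of $(R,p,v,\pa_yp,\pa_yv)$. The Cauchy--Kowalevskaya theorem applies.
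\end{proof}

\section{Approximate solutions of the Einstein equations}\label{sec-approx}

Fix $(R^*,v^*)$ as in Theorem \ref{thm-mem}, on a short closed time interval, with corresponding $Y^*$. Fix $s_0\ge2$ with $(s_0-1)\min R^*>4$, and put
\[
\Sigma=\{s\in\mathbb C:\ -s_0<\operatorname{Re}s<s_1,\ |\operatorname{Im}s|<1\}.
\]
Let $\mathcal H_j$ be the space of holomorphic functions on $\Sigma$ with norm $\max_{i\le j}\sup_\Sigma|e^{\mu s}\pa_s^iF|$. It is a module over the bounded holomorphic functions, and it embeds in them. Unless stated otherwise, $\mu=\frac12$ and $s_1=\delta/\eps$, with $\delta>0$ to be chosen.

The unknown is $\bz=(W,H)$, where $W=(W_0,W_1)$ depends only on $x$ and
\[
R=R^*+\pa_t^{-1}W_0,\qquad v=v^*+W_1 .
\]
By (\ref{cauchy}),
\begin{equation}\label{YW}
\|Y-Y^*-(0,0,W)\|_\sigma\le C\alpha\|W\|_\sigma .
\end{equation}
The space $\mathcal X_\sigma$ consists of those $\bz$ satisfying (\ref{bc}) for which $\|\bz\|_\sigma<\infty$, where $A$ takes values in $\mathcal H_1$ and $U,B,\psi$ in $\mathcal H_2$. Define
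\[
\bF(\bz)=\big(\lambda+\eps Q_0,\ \ \pa_t^{-1}(Q_i)_{i=1}^q+W_1|_{t=0},\ \ \mathcal E\big),
\]
and let $\mathcal Y_\sigma$ be the corresponding space of triples, the last entry taking values in $\mathcal H_0$.

Let $\lambda_WW=(W_0+W_1\cdot\pa_yR^*)/R^*$. Evaluate the coefficient $G^0$ of $\pa_tJ$ in $(Q_i)$ at $\eps=0$, $J=(Y^*,0,0,0,0)$. Write its action on $((0,0,W),H,H',0,0)|_{s=0}$ as $\mathcal AW+\mathcal BH$. Put
\[
\bL\bz=\big(\lambda_WW,\ \ [\mathcal AW+\mathcal BH]_0^t+W_1|_{t=0},\ \ \bL_3\bz\big),
\]
where $\bL_3\bz$ is the right side of (\ref{ode}), with coefficients evaluated at $Y^*$ and with $\lambda$ replaced by $\lambda_WW$. By (\ref{Qlim}) and Theorem \ref{thm-mem}, the matrix $(\lambda_W,\mathcal A)$ has an analytic inverse. Fix $\sigma_0\le\frac12$ so that fact 3) applies to the finitely many holomorphic functions that occur.

\begin{lemma}\label{lem-inv}
For $\sigma\le2\sigma_0$, $\frac12\le\mu\le\frac78$ and $2\le s_1\le\infty$, the operator $\bL$ has a right inverse $\bG$, with a bound $C_0$ independent of $\sigma,\mu,s_1,\alpha$. For $s_1=\infty$ it is a two-sided inverse.
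\end{lemma}

\begin{proof}
The operators
\[
I_0F=\int_0^se^{s'-s}F(s')\,ds',\qquad I_1F=-\int_s^{s_1}F(s')\,ds'
\]
map $\mathcal H_j$ to $\mathcal H_{j+1}$ with uniform bounds. This is seen by integrating along horizontal and vertical segments. They are right inverses of $\pa_s+1$ and $\pa_s$, and $I_0F$ vanishes at $s=0$.

The only zero of $1-e^{-s}$ in $\Sigma$ is $s=0$, so $I_2F=(1-e^{-s})^{-1}I_0F$ is holomorphic. It satisfies the $\mathcal H_1$ bound directly on $|s|\ge\frac12$, and then on $|s|\le\frac12$ by the maximum principle.

Now let $\bL\bz=(F_1,F_2,F_3)$. The first equation prescribes $\lambda_WW$. The system (\ref{ode}) is then triangular: solve for $B,\psi,U,A$ in turn, using $I_1I_2$, $I_1^2$, $I_0I_1$ and $I_0$ respectively. This respects (\ref{bc}). At $t=0$ the second equation gives $W_1$, and hence $W$. It then gives $\mathcal AW$ for all $t$, and $W$ is recovered from $(\lambda_WW,\mathcal AW)$. For $s_1=\infty$ each step has only one holomorphic decaying solution satisfying (\ref{bc}).
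\end{proof}

\begin{lemma}\label{lem-lip}
There is $C_1$, independent of $\alpha,M,\delta,\Lambda$, with the following property. Let $M\ge1$, let $\delta\le1/M$ be small, let $\alpha\Lambda\ge3M$, and let $\eps$ be small depending on these numbers. Then $\|\bF(0)\|_{\sigma_0}\le C_1\eps$, and for $\sigma\le\sigma_0$ and $\|\bz\|_\sigma\le M\eps$,
\begin{equation}\label{DF}
\|(D\bF(\bz)-\bL)\dot\bz\|_{\sigma-\Lambda\eps}\le C_1\Big(\alpha+\delta+\frac1{\alpha\Lambda}\Big)\|\dot\bz\|_\sigma .
\end{equation}
\end{lemma}

\begin{proof}
Normalise $\|\dot\bz\|_\sigma=1$, and measure everything else at width $\sigma-\Lambda\eps$. By (\ref{cauchy}), the operators $(\eps\pa)^j$, $1\le j\le3$, then have norm at most $3/(\alpha\Lambda)$. We may assume that $M\eps\le\delta$ and that $|r|\le2\delta$ on $\Sigma$. It follows that
\[
\|Y-Y^*\|+\|\bH\|\le CM\eps,\quad\|\bp\|\le C\delta,\quad\|\pa J\|+\|\dot J\|\le C,\quad\|\eps\pa\dot J\|\le\frac C{\alpha\Lambda}.
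\]
In particular fact 3) applies to all coefficients. These bounds and (\ref{YW}) give (\ref{DF}) for the first component.

For the second component, the variation of a quasilinear expression is
\[
\pa_t(G^0\dot J)+\pa_i(G^i\dot J)+\tilde G\dot J,
\]
where $\tilde G$ is affine in $\pa J$ and hence bounded. After applying $\pa_t^{-1}$, the last two terms are $\cO(\alpha)$ by (\ref{cauchy}). The first becomes $[G^0\dot J]_0^t$. The difference between $G^0\dot J$ and $\mathcal A\dot W+\mathcal B\dot H$ is $\cO(\alpha+\delta+1/(\alpha\Lambda))$.

For the third component, write $\Phi=f\Phi_1+\Phi_2\bH$ with $\Phi_1,\Phi_2$ holomorphic, using Lemma \ref{lem-main}. The variation is $\Phi_Y\dot Y+\Phi_{\bH}\dot\bH+\Phi_{\bp}\dot\bp$. The coefficients $\Phi_Y$ and $\Phi_{\bH}$ differ from their values at $(Y^*,0,e^{-s},0)$ by $\cO(\delta)$, with values in $\mathcal H_0$ and in the bounded functions respectively. So the first two terms equal $\bL_3\dot\bz$ up to the error allowed in (\ref{DF}). The non-zero entries of $\dot\bp$ have the form $(\eps\pa)^j\dot Y$ or $s(\eps\pa)^j\dot Y$ with $1\le j\le3$. Both $\Phi_{\bp}$ and $s\Phi_{\bp}$ are bounded with values in $\mathcal H_0$, because $se^{-s}$ is, and because $\|s\bH\|\le C\delta M\le C$. Hence the third term is $\cO(1/(\alpha\Lambda))$.

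Finally, $Y^*$ solves (\ref{mem}), so the first two components of $\bF(0)$ are $\cO(\eps)$ by Lemma \ref{lem-hor}. The function $\Phi(Y^*,\bp,f,0)$ vanishes both for $f=0$ and for $\bp=0$. The third component is therefore a bounded multiple of $e^{-s}\bp$, which is $\cO(\eps)$ in $\mathcal H_0$.
\end{proof}

\begin{theorem}\label{thm-app}
There are $\alpha,\delta,c>0$ such that for small $\eps$ there is a real $\bz^\eps$, with $(R^\eps,v^\eps)=(R_0,v_0)$ at $t=0$, satisfying
\[
\|\bz^\eps\|_{\sigma_0/2}\le C\eps,\qquad\|\bF(\bz^\eps)\|_{\sigma_0/2}\le Ce^{-c/\eps}.
\]
There is also a formal solution $\sum_{l\ge1}\eps^l\bz^{(l)}$ of $\bF=0$ on the infinite strip, with coefficients independent of $\eps$, and for every $p$
\begin{equation}\label{series}
\Big\|\bz^\eps-\sum_{l=1}^p\eps^l\bz^{(l)}\Big\|_{\sigma_0/2}\le C_p\eps^{p+1}.
\end{equation}
\end{theorem}

\begin{proof}
We begin with the formal series, taking $s_1=\infty$ and substituting $r=\eps s$. Let $\bL^0$ be the derivative of $\bF$ at $\bz=0$, $\eps=0$. Of the error terms in the last proof only those of size $\alpha$ remain, and they lose no width. Thus $\|\bL^0-\bL\|\le C\alpha$ for $\sigma\le2\sigma_0$ and $\frac12\le\mu\le\frac78$. Fix $\alpha$ so small that $\bL^0$ is invertible by a Neumann series and $6C_0C_1\alpha\le1$.

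The equation at order $\eps^l$ prescribes $\bL^0\bz^{(l)}$ as a polynomial in $s$, in the earlier coefficients and in their derivatives. Only $s$-derivatives controlled by the norm of $\mathcal X_\sigma$ occur. Each term of the third component has a factor $e^{-s}$ or a factor from an earlier $H^{(j)}$. So each step costs an arbitrarily small decrease of $\sigma$ and of $\mu$. Making these decreases summable, as is done for the width in \cite[\S4]{bks}, we obtain all the $\bz^{(l)}$ with $\sigma=\frac32\sigma_0$ and $\mu=\frac34$.

Next fix $M>1+2C_0C_1+\|\bz^{(1)}\|_{\sigma_0}$. Then fix $\delta$ and $\Lambda$ so that (\ref{DF}) implies (\ref{lip}). Theorem \ref{thm-it} gives $\bz^\eps$, and every operation preserves reality for real $s$. The second component of $(\bL-\bF)(\bz)$ vanishes at $t=0$, so $W_1|_{t=0}=0$ for every iterate.

Let $\tilde\bz$ be the partial sum in (\ref{series}). For small $\eps$ it satisfies $\|\tilde\bz\|_{\sigma_0}\le M\eps$. Taylor's formula in $\eps$, at fixed $s\in\Sigma$, gives $\|\bF(\tilde\bz)\|_{\sigma_0}\le C_p\eps^{p+1}$, the powers of $s$ being absorbed in passing from $\mu=\frac34$ to $\mu=\frac12$. The operators $\bG$ for $s_1=\delta/\eps$ and for $s_1=\infty$ differ only through integrals over $(\delta/\eps,\infty)$. Hence $\bG\bL\tilde\bz-\tilde\bz=\cO(e^{-\delta/(4\eps)})$. Thus $\bT(\tilde\bz)-\tilde\bz=\cO(\eps^{p+1})$, and (\ref{compare}) gives (\ref{series}).
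\end{proof}

The remaining components of the Ricci tensor are controlled by a quantitative form of the Bondi--Sachs argument \cite{sachs}.

\begin{corollary}\label{cor-res}
There are $T_0,\delta_1,c>0$ such that, for $|t|\le T_0$, $y\in\Omega$ and $1-s_0\le s\le\delta_1/\eps$, the metric (\ref{ansatz}) defined by $\bz^\eps$ satisfies, for all $j$,
\[
|\pa^j(Y^\eps-Y^*)|\le C_j\eps,\quad|(\pa_s,\pa)^jH^\eps|\le C_j\eps e^{-s/2},\quad|(\pa_s,\eps\pa)^j(E,E_*)|\le C_je^{-c/\eps}.
\]
\end{corollary}

\begin{proof}
The first two bounds follow from facts 1) and 2) and Cauchy's estimate in $s$. Call a quantity negligible if it obeys the third bound for some $c>0$. The main components are negligible, and by (\ref{hor}) so are $E(u,u)$ and $E(u,e_i)$ at $s=0$. Hence, up to negligible terms, $E=\ell^\flat\otimes\varpi+\varpi\otimes\ell^\flat$ for a one-form $\varpi$.

The contracted Bianchi identity for $g$ reads
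\begin{equation}\label{bianchi}
\eps\dv E+E(\chi^\sharp,\cdot)-\tfrac12\eps\,d\tr E=-\eps E_*\chi-\tfrac12\eps\,dE_* .
\end{equation}
Put $b=\eps\dv\ell+\chi(\ell)=(1+r)^{-1}+\cO(\eps)$. Then (\ref{bianchi}) shows that
\begin{equation}\label{transport}
b\varpi+\eps\nabla_\ell\varpi+\eps\nabla_{\varpi^\sharp}\ell^\flat+\big(\eps\dv\varpi+\chi(\varpi^\sharp)\big)\ell^\flat-\eps\,d(\varpi(\ell))
\end{equation}
is negligible. Since $\ell$ is null and geodesic, the value of (\ref{transport}) on $\ell$ is $b\varpi(\ell)$. So $\varpi(\ell)$ is negligible.

Next evaluate (\ref{transport}) on $e_i$, using $\nabla_\ell\ell=0$ and $\nabla_\ell e_i\in\ker O$. This gives a linear system of ordinary differential equations in $s$ for the $\varpi(e_i)$. Its coefficients are bounded with all derivatives, and its source and its data at $s=0$ are negligible. Gronwall's inequality costs a factor $e^{C|s|}$, and differentiating the system costs only further powers of $s$. So the $\varpi(e_i)$ are negligible if $\delta_1$ is small.

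Up to negligible terms we now have $\varpi=\varpi_0\ell^\flat$, and (\ref{transport}) becomes $2(\pa_s\varpi_0+b\varpi_0)\ell^\flat$. Since $\varpi_0$ is negligible at $s=0$, it is negligible throughout.
\end{proof}

\section{Exact solutions in weighted spaces}\label{sec-exact}

Assume for now that $\Omega=\mathbb T^q$, and return to the Minkowski coordinates $(t,y,S)$. The maps (\ref{coords}) for $Y^\eps$ converge smoothly as $\eps\to0$, and $\ell$ is transversal to the membrane. So they are diffeomorphisms onto a collar of uniform size. Put
\[
\zeta=N(S-R^\eps(t,y)),\qquad\Xi=(1+S-R^\eps(t,y))^N .
\]
On the membrane $\ell(S-R)=Rw^2$. Hence, in the collar,
\begin{equation}\label{szeta}
\frac{\zeta}{Rw^2}=s\big(1+\cO(\eps+|r|)\big),\qquad\frac N{w^2}\log\frac S{R^\eps}=s\big(1+\cO(\eps+|r|)\big),
\end{equation}
where $R$ and $w\ge1$ are now those of $Y^*(t,y)$. The factors in brackets have bounded derivatives in $(x,r)$.

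Multiply $h-\eta$ and $\psi$ by a fixed cut-off function of $S-R^\eps$, equal to $1$ near zero and supported in a sufficiently thin collar. After decreasing $T_0$, this defines $(h^a,\varrho^a=Se^{\eps\psi^a})$ on $|t|\le T_0$, $\zeta\ge-3$.

Until \S\ref{sec-sum} we multiply all lengths by $N$, so that $\pa$ now means $\eps$ times a derivative in $(t,y,S)$. The symbols $S$ and $\varrho$ keep their values, and $\chi=N\,d\log\varrho$. Then (\ref{EE}) becomes
\[
E=\Ric(h)-\nabla\chi-\eps\chi\otimes\chi,\qquad E_*=\dv\chi+|\chi|^2-(1-\eps)\varrho^{-2}.
\]
Sobolev norms refer to Lebesgue measure in $(Ny,\zeta)$. The constants in the embedding, product and extension theorems are then uniform in $N$.

The cut-off acts only where $s\ge cN$. So Corollary \ref{cor-res} gives, for all sufficiently small $\nu>0$,
\begin{equation}\label{ga}
|\pa^j(h^a-\eta,\psi^a)|\le C_j\Xi^{-2\nu},\qquad|\pa^j(E^a,E^a_*)|\le C_je^{-cN}\Xi^{-\nu},
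\end{equation}
and these quantities vanish for $S\ge C$. Moreover $h^a=\eta+\tilde fO^2+\cO(\eps)$ with $0\le\tilde f\le C$. Thus $h^a$ is uniformly Lorentzian and the slices $t=\mathrm{const}$ are uniformly spacelike.

Invariant Cauchy data on $t=0$ consist of a metric $\gamma$ and a second fundamental form $K$ on the orbit space, the function $\varrho$, and the normal component $K_*$ of $\chi$. With $\chi$ restricted to the slice, the $D$-dimensional vacuum constraints are
\begin{equation}\label{constr}
\begin{gathered}
\operatorname{Scal}_\gamma-2\dv\chi-(1+\eps)|\chi|^2+(1-\eps)\varrho^{-2}+(\tr K+K_*)^2-|K|^2-\eps K_*^2=0,\\
\dv K+K(\chi^\sharp,\cdot)-\eps K_*\chi-d(\tr K+K_*)=0 .
\end{gathered}
\end{equation}

\begin{theorem}\label{thm-constr}
Let $\nu>0$ be small and let $l>q+3$ be an integer. For large $N$, the system (\ref{constr}) has a smooth solution on $\zeta>-2$ of the form
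\begin{equation}\label{param}
\gamma=\gamma^a,\quad\varrho=\varrho^ae^{\eps\varphi},\quad K=K^a+\mathcal L_V\gamma,\quad K_*=K_*^a-\dv V+\chi^a(V),
\end{equation}
where $\bv=(\varphi,V)$ satisfies $\|S^{-1}\Xi^\nu\bv\|_{H^{l+2}}\le Ce^{-cN}$. For each such $N$, $\bv$ and its derivatives are $\cO(S^{-3N/4})$ as $S\to\infty$.
\end{theorem}

\begin{proof}
The parametrisation (\ref{param}) is chosen, like that of \textsc{Corvino \& Schoen}~\cite{cs}, to make the principal part diagonal. After dividing the first equation by $-2$, the system (\ref{constr}) becomes
\begin{equation}\label{semi}
P\bv=F_0+\mathcal N(\bv,\pa\bv).
\end{equation}
Here $F_0$ is linear in $(E^a,E^a_*)$, and $\mathcal N$ vanishes to second order, with uniform bounds. The operator $P$ has scalar principal part $\gamma^{ij}\pa_i\pa_j$, and its coefficients are bounded with all derivatives. For flat data $\chi$ has length $1/S$ and points in the $S$ direction, and $P$ reduces to
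\[
P_0=\Delta+S^{-1}\pa_S+\eps\,\cO(S^{-1})\pa+\eps\,\cO(S^{-2}).
\]
By (\ref{ga}), the coefficients of $P-P_0$ decay exponentially in $\zeta$ and vanish for $S\ge C$.

\emph{Coercivity outside the layer.} Let $|\pa\phi|\le C/S$, and let $\bv$ have compact support in $\zeta>\zeta_1$. Integration by parts gives
\begin{equation}\label{coer}
-(e^\phi Pe^{-\phi}\bv,\bv)_{L^2}\ge\int\tfrac12|\pa\bv|^2+\big(S^{-1}\pa_S\phi-|\pa\phi|^2-o(1)S^{-2}\big)|\bv|^2,
\end{equation}
where $o(1)\to0$ as $N,\zeta_1\to\infty$. For $\phi=\nu\log\Xi$ we have $S^{-1}\pa_S\phi\ge c\nu S^{-2}$ and $|\pa\phi|^2\le C\nu^2S^{-2}$. Fix $\nu$ small and then $\zeta_1$ large, so that the bracket is at least $cS^{-2}$.

Let $P_\nu=\Xi^\nu P\Xi^{-\nu}$, with formal adjoint $P_\nu^*$. Cutting off between $\zeta_1$ and $\zeta_1+1$, we find for all $\bv\in C_c^\infty(\zeta>-3)$ that
\begin{equation}\label{far}
\|(S^{-1}\bv,\pa\bv)\|_{L^2(\zeta>\zeta_1+1)}\le C\|SP_\nu^*\bv\|_{L^2}+C\|\bv\|_{H^1(\zeta<\zeta_1+1)}.
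\end{equation}

\emph{A Carleman estimate in the layer.} We use the following classical estimate \cite[Ch.~VIII]{hor}. Let $\tilde P$ have a real, scalar, uniformly elliptic principal part of second order with coefficients bounded in $C^1$, and bounded lower order coefficients. Let $a=e^{-C_2\zeta}$ with $C_2$ large. Then for all large $\tau$ and all $\bv\in C_c^\infty(-3<\zeta<\zeta_1+3)$,
\[
\tau\|e^{\tau a}(\bv,\pa\bv)\|_{L^2}^2\le C\|e^{\tau a}\tilde P\bv\|_{L^2}^2 .
\]
The constants are uniform in $N$, because the estimates on unit balls can be added using a partition of unity, the commutators being absorbed on the left. Take $\tilde P=P_\nu^*$ and cut off between $\zeta_1+2$ and $\zeta_1+3$. Since $a$ is decreasing,
\[
\|\bv\|_{H^1(\zeta<\zeta_1+1)}\le C_\tau\|SP_\nu^*\bv\|_{L^2}+C\tau^{-1/2}\|\bv\|_{H^1(\zeta_1+2<\zeta<\zeta_1+3)}.
\]
Fix $\tau$ large and combine this with (\ref{far}), as is done for exterior resolvent estimates in \cite{burq}. The result is
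\[
\|S^{-1}\bv\|_{L^2}\le C\|SP_\nu^*\bv\|_{L^2}\qquad\mbox{for all }\bv\in C_c^\infty(\zeta>-3).
\]

\emph{Solution of (\ref{semi}).} By duality, $P_\nu\bv=F$ has a solution on $\zeta>-3$, linear in $F$, with $\|S^{-1}\bv\|_{L^2}\le C\|SF\|_{L^2}$. Extend sources from $\zeta>-2$ to $\zeta>-3$, and sum the interior elliptic estimates over small balls of fixed radius. This gives a right inverse of $P$ on $\zeta>-2$ with
\[
\|S^{-1}\Xi^\nu P^{-1}F\|_{H^{l+2}}\le C\|S\,\Xi^\nu F\|_{H^l}.
\]
For large $N$ we have $S^3\le C\Xi^\nu$, so $\mathcal N$ obeys uniform quadratic estimates between these norms. The norm of $F_0$ is $\cO(e^{-cN})$ by (\ref{ga}), since the volume of its support is polynomial in $N$. The contraction mapping principle solves (\ref{semi}), and the solution is smooth by elliptic regularity.

\emph{Decay.} Fix $N$. We already know that $(\bv,\pa\bv)=\cO(S^{1-\nu N})$. Hence $|\mathcal N|\le o(1)(S^{-2}|\bv|+S^{-1}|\pa\bv|)$ as $S\to\infty$. Choose $\phi(S)$ with $S\pa_S\phi=\frac78$ for $S<S_1$ and $S\pa_S\phi=\frac\nu2$ for $S>S_1$. The bracket in (\ref{coer}) is again at least $cS^{-2}$. Apply (\ref{coer}) to $e^\phi\bv$, cut off to large $S$, absorb $\mathcal N$, and let $S_1\to\infty$. This gives $S^{7N/8-1}\bv\in L^2$, and interior estimates give the stated decay.
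\end{proof}

\begin{theorem}\label{thm-evol}
There are $T,c>0$ such that for large $N$ the data of Theorem \ref{thm-constr} have a smooth vacuum development $(h,\varrho=\varrho^ae^{\eps\varphi})$ on $0\le t\le T$, $\zeta\ge-1$. On each slice $\bw=(h-h^a,\varphi)$ satisfies
\[
\|\Xi^{\nu/2}(\bw,\pa\bw)\|_{H^l}\le Ce^{-cN}.
\]
\end{theorem}

\begin{proof}
We use a wave gauge relative to $h^a$ (cf.\ \cite{cb}). Put
\[
\Upsilon_\mu=h_{\mu\rho}h^{\iota\kappa}\big(\Gamma^\rho_{\iota\kappa}[h]-\Gamma^\rho_{\iota\kappa}[h^a]\big)-\pa_\mu\varphi,
\]
and consider the reduced equations $E_{\mu\rho}=\nabla_{(\mu}\Upsilon_{\rho)}$, $E_*=0$. The Hessian of $\varphi$ cancels from the first of these, so they take the form
\begin{equation}\label{wave}
h^{\mu\rho}\pa_\mu\pa_\rho\bw=F_1+\mathcal G(\bw,\pa\bw),\qquad\mathcal G(0,0)=0.
\end{equation}
Here $F_1$ is linear in $(E^a,E_*^a)$, and $\mathcal G$ is smooth with bounds uniform in $N$ and in the point.

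At $t=0$ take $h=h^a$, and take $\varphi$ from Theorem \ref{thm-constr}. The time derivatives of $\varphi$ and of the spatial components of $h$ are fixed by $K_*$ and $K$. Those of the other components are fixed by $\Upsilon=0$. Since $S\le C\Xi^{\nu/2}$, these data are $\cO(e^{-cN})$ in the norm of the theorem.

Extend the problem to all $\zeta\in\mathbb R$ without changing it on $\zeta\ge-\frac32$. To do so, cut off the data and $F_1$, and replace $\zeta$, in the coefficients and in $\Xi$, by a smooth function of $\zeta$ with values above $-2$. Let $\mathsf E$ be the square root of the standard energy of order $l$ for $\Xi^{\nu/2}\bw$, defined with the unit normal to the slices. The derivatives of $\log\Xi$ are bounded. So, as long as $\mathsf E$ stays below a fixed small constant, the energy inequality for quasilinear wave systems gives
\[
\frac1N\frac{d\mathsf E}{dt}\le C\mathsf E+Ce^{-cN},\qquad\mbox{hence}\qquad\mathsf E(t)\le Ce^{(Ct-c)N}.
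\]
For large $N$ the solution therefore exists, and is smooth, up to $T=\min(T_0,c/(2C))$, and it obeys the stated bound with $c/2$ in place of $c$.

It remains to show that $\Upsilon=0$. For $|\zeta|\le1$, (\ref{szeta}) gives $h=\eta+fO^2+\cO(\eps)$ with $f=e^{-\zeta/(Rw^2)}$. Therefore
\begin{equation}\label{barrier}
\grad_h\zeta=w\big((1-f)n+fu\big)+\cO(\eps),\qquad|d\zeta|_h^2=w^2(1-f)+\cO(\eps).
\end{equation}
So $\grad_h\zeta$ is future timelike for $-1\le\zeta\le-C\eps$, and there $\zeta$ decreases along future causal curves. The region $\zeta\ge-1$ thus lies in the domain of dependence of its initial slice. On that slice $\Upsilon=0$, and the constraints together with the reduced equations give $\pa\Upsilon=0$. By (\ref{bianchi}), $\Upsilon$ solves the homogeneous wave equation
\[
\Box_h\Upsilon_\mu+\Ric(h)_\mu{}^\rho\Upsilon_\rho+2\chi^\rho\nabla_{(\mu}\Upsilon_{\rho)}=0 .
\]
Hence $\Upsilon=0$, and so $E=0$ and $E_*=0$.
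\end{proof}

\subsection{Summary of the Einstein to membrane reduction}\label{sec-sum}

We return to the original units and state the approximation theorems.

\begin{theorem}\label{main}
Let $q\ge1$ and $j_0\ge0$, and let $\Omega$ be a flat torus $\mathbb T^q$ or a closed ball in $\mathbb R^q$. Let $R_0>0$ and $v_0$, with $|v_0|<1$, be analytic near $\Omega$. Let $(R^*,v^*)$ be the solution of (\ref{mem}) with these data, and let $w$ and $O$ be evaluated on it at $(t,y)$. Then there are $T,\nu,c,C,N_0>0$ with the following property.

For every $N\ge N_0$ there are a function $R^\eps$, with $R^\eps|_{t=0}=R_0$ and $\|R^\eps-R^*\|_{C^{j_0}}\le C/N$, and a smooth Lorentzian metric $g=h+\varrho^2d\Omega_N$ with $\Ric(g)=0$ on
\[
\{0\le t\le T,\ y\in\Omega,\ S\ge R^\eps(t,y)-1/N\}\times\mathbb S^N,
\]
such that:
\begin{description}
\item{(i)} The estimate (\ref{intro-est}) holds. It remains true when $(N^{-1}\pa_{t,y,S})^j$, $j\le j_0$, is applied inside the absolute values.
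\item{(ii)} For each $N$, the Cauchy data at $t=0$ differ from flat data by $\cO(S^{-3N/4})$ as $S\to\infty$, together with their derivatives.
\item{(iii)} On $S=R^\eps$ we have $|d(S-R^\eps)|_g^2=\cO(e^{-cN})$, and no future causal curve crosses $S=R^\eps-C/N^2$ outwards.
\end{description}
\end{theorem}

\begin{theorem}\label{allorders}
In a collar of $S=R^\eps$ whose width does not depend on $N$, the metric of Theorem \ref{main} differs by $\cO(e^{-cN})$ in $C^{j_0}$ from a metric of the form (\ref{ansatz}). Outside the collar it differs by the same amount from the Minkowski metric. The functions $R^\eps,v^\eps,H^\eps$ in (\ref{ansatz}) have the complete asymptotic expansions (\ref{series}) in powers of $1/N$, and $(R^\eps,v^\eps)=(R_0,v_0)$ at $t=0$.
\end{theorem}

\begin{proof}[Proof of both theorems]
Let $\Omega=\mathbb T^q$. Apply Theorems \ref{thm-constr} and \ref{thm-evol} with $l>j_0+q+3$. Sobolev embedding, with (\ref{wave}) for the time derivatives, bounds $\bw$ and its first $j_0$ derivatives by $Ce^{-cN}\Xi^{-\nu/2}$. Together with Theorem \ref{thm-app}, this proves Theorem \ref{allorders}.

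By (\ref{szeta}), in a thin collar $e^{-s}O^2$ differs from the leading term $(R^\eps/S)^{N/w^2}O\otimes O$ by $\cO(\eps(1+s^2)e^{-3s/4})$, together with scaled derivatives. Also $H^\eps=\cO(\eps e^{-s/2})$. Where $S-R^\eps\ge c$, the leading term is $\cO(\eps\Xi^{-\nu})$ for small $\nu$. This proves (i), after decreasing $\nu$. Part (ii) is contained in Theorem \ref{thm-constr}. Part (iii) follows from (\ref{barrier}) and from the fact that $r=0$ is exactly null for $h^a$.

If $\Omega$ is a ball, carry out \S\ref{sec-approx} on a slightly larger ball, placed in a large torus. Cut off $h^a-\eta$ and $\psi^a$ in $y$ outside a neighbourhood of $\Omega$. Beyond their support, continue $R^\eps$ to a positive function on the torus with uniform smooth bounds. In (\ref{semi}) and (\ref{wave}), multiply $F_0$ and $F_1$ by a second cut-off in $y$, equal to $1$ near $\Omega$ and supported where the first equals $1$. The existence proofs and the estimates are unchanged. The constraints and the reduced equations now hold over a fixed neighbourhood of $\Omega$. Propagation speeds are bounded uniformly in $N$, so $\Upsilon=0$ over $\Omega$ once $T$ is decreased.
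\end{proof}

\section{Concluding remarks}\label{sec-cr}

Theorem \ref{main} shows that stationarity of the leading order shape is not necessary for a large $D$ limit. For a periodic membrane released from rest, (\ref{mem}) gives
\[
\pa_tR=0,\qquad\pa_t^2R=-\pa_yR_0\cdot\pa_y\log(R_0w)\qquad\mbox{at }t=0 .
\]
The second expression does not vanish identically for, say, $R_0=1+\frac14\cos y$. The corresponding vacuum black strings change shape by an amount independent of $D$, in a time independent of $D$.

This is consistent with the ill-posedness described in \cite{erw}. For $q=1$, linearise (\ref{mem}) about the Schwarzschild membrane $R=(1-y^2)^{1/2}$, $v=0$, on $0<y<1$. The normal displacement $f$ satisfies
\[
f_{tt}+2(y\pa_y-1)f_t+y^2f_{yy}=0 .
\]
The solutions $y^p\exp((1-p\pm\sqrt{1-p})t)$, with $p$ large and imaginary, grow at rates of order $|p|^{1/2}$. So the analytic class in Theorem \ref{thm-mem} cannot be replaced by a Sobolev class with the usual linear estimates.

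The result has three limitations. The time $T$ may be shorter than the lifespan of the membrane, and the Cauchy data are specially prepared; removing either restriction would call for a stability theory of the layer. Since the result is local in time, (iii) locates a one-way barrier and not an event horizon. Finally, membranes of spherical topology meet the axis $S=0$, and for these we obtain only the local statement away from the axis. The validity of the parabolic equations of \cite{est15}, on horizon lengths of order $D^{-1/2}$, is a separate question that is not addressed here.

\appendix
\section{Auxiliary estimates in analytic spaces}\label{app}

Here we prove facts 1)--3) of \S\ref{sec-ck}. Products may be taken in any Banach algebra or module.

1) Leibniz's rule gives $|FG|_l\le\sum_j\binom lj|F|_j|G|_{l-j}$. Multiply by $\sigma^l/l!$ and sum. For $|t|\le\alpha\sigma$, the Taylor series of $F$ in $t$ is dominated term by term by the series defining $\|F\|_\sigma$.

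2) We have $|\pa F|_l\le\alpha^{-1}|F|_{l+1}$. So $\alpha\|\pa F\|_{\sigma-d}$ is at most the derivative, at $\sigma-d$, of the non-negative convex function $\sigma\mapsto\|F\|_\sigma$. That derivative is at most $\|F\|_\sigma/d$. Next, a derivative of $\pa_t^{-1}F$ vanishes at $t=0$ unless it contains $\alpha\pa_t$, and $\alpha\pa_t\pa_t^{-1}=\alpha$. Hence $|\pa_t^{-1}F|_l\le\alpha|F|_{l-1}$ and $|\pa_t^{-1}\pa_yF|_l\le\alpha|F|_l$. Since $\sigma\le1$, the other two bounds follow.

3) Expand $G=\sum_\iota G_\iota(x)z^\iota$ over multi-indices $\iota$. Since $\alpha\le1$, Cauchy's inequalities give $|G_\iota|_l\le C\,l!\,d^{-l-|\iota|}$ for some $d>0$. Hence $\|G_\iota\|_\sigma\le2Cd^{-|\iota|}$ for $\sigma\le d/2$. By 1), the series $\sum_\iota G_\iota F^\iota$ converges when $\|F\|_\sigma\le d/2$, and its terms with $\iota\ne0$ sum to $\cO(\|F\|_\sigma)$. The same proof applies when $G$ and $F$ also depend boundedly and holomorphically on $s\in\Sigma$.

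\begin{thebibliography}{99}\small

\bibitem{bdmms} S.~Bhattacharyya, A.~De, S.~Minwalla, R.~Mohan \& A.~Saha. A membrane paradigm at large $D$. \emph{JHEP} 04 (2016) 076.

\bibitem{bmmt} S.~Bhattacharyya, M.~Mandlik, S.~Minwalla \& S.~Thakur. A charged membrane paradigm at large $D$. \emph{JHEP} 04 (2016) 128.

\bibitem{bks} T.J.~Bridges, A.~Kostianko \& G.~Schneider. A proof of validity for multiphase Whitham modulation theory. arXiv:2003.10732 (2020).

\bibitem{burq} N.~Burq. D\'ecroissance de l'\'energie locale de l'\'equation des ondes pour le probl\`eme ext\'erieur et absence de r\'esonance au voisinage du r\'eel. \emph{Acta Math.} 180 (1998) 1--29.

\bibitem{cb} Y.~Choquet-Bruhat. \emph{General Relativity and the Einstein Equations}. Oxford University Press (2009).

\bibitem{cs} J.~Corvino \& R.M.~Schoen. On the asymptotics for the vacuum Einstein constraint equations. \emph{J. Differential Geom.} 73 (2006) 185--217.

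\bibitem{ddmms} Y.~Dandekar, A.~De, S.~Mazumdar, S.~Minwalla \& A.~Saha. The large $D$ black hole membrane paradigm at first subleading order. \emph{JHEP} 12 (2016) 113; arXiv:1607.06475.

\bibitem{eo} C.~Eling \& Y.~Oz. Relativistic CFT hydrodynamics from the membrane paradigm. \emph{JHEP} 02 (2010) 069; arXiv:0906.4999.

\bibitem{eh} R.~Emparan \& C.P.~Herzog. Large $D$ limit of Einstein's equations. \emph{Rev. Mod. Phys.} 92 (2020) 045005.

\bibitem{erw} R.~Emparan, J.~Rafecas-Ventosa \& B.~Way. General effective theories of black holes in the large $D$ limit. arXiv:2512.14186 (2025).

\bibitem{esstt} R.~Emparan, T.~Shiromizu, R.~Suzuki, K.~Tanabe \& T.~Tanaka. Effective theory of black holes in the $1/D$ expansion. \emph{JHEP} 06 (2015) 159.

\bibitem{est13} R.~Emparan, R.~Suzuki \& K.~Tanabe. The large $D$ limit of General Relativity. \emph{JHEP} 06 (2013) 009.

\bibitem{est15} R.~Emparan, R.~Suzuki \& K.~Tanabe. Evolution and end point of the black string instability: large $D$ solution. \emph{Phys. Rev. Lett.} 115 (2015) 091102.

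\bibitem{gj} E.~Gourgoulhon \& J.L.~Jaramillo. A $3+1$ perspective on null hypersurfaces and isolated horizons. \emph{Phys. Rep.} 423 (2006) 159--294.

\bibitem{hkm} S.~Halder, M.~Kurian \& M.~Mandlik. A fluid dual to large $D$ membrane paradigm at first subleading order. arXiv:2609.15512 (2026).

\bibitem{hor} L.~H\"ormander. \emph{Linear Partial Differential Operators}. Springer (1963).

\bibitem{nei} A.I.~Neishtadt. The separation of motions in systems with rapidly rotating phase. \emph{J. Appl. Math. Mech.} 48 (1984) 133--139.

\bibitem{ovs} L.V.~Ovsyannikov. A singular operator in a scale of Banach spaces. \emph{Dokl. Akad. Nauk SSSR} 163 (1965) 819--822.

\bibitem{sachs} R.K.~Sachs. Gravitational waves in general relativity VIII. Waves in asymptotically flat space-time. \emph{Proc. R. Soc. Lond. A} 270 (1962) 103--126.

\bibitem{wag} C.~Wagschal. Le probl\`eme de Goursat non lin\'eaire. \emph{J. Math. Pures Appl.} 58 (1979) 309--337.

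\end{thebibliography}

\end{document}
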